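# Minimal surfaces in narrow cones: a counterexample to Meeks' conjecture and sharp growth thresholds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct smooth, complete, properly immersed minimal surfaces in $\mathbb R^3$ that lie, outside a compact set, in arbitrarily narrow cones about a plane, yet are non-parabolic and have superquadratic area growth. This disproves Meeks' Quadratic Area Growth Conjecture. We determine the optimal growth exponent for every aperture. For stationary integral $n$-varifolds, we show that height at most $cr/\sqrt{\log r}$ forces Euclidean volume growth if and only if $n(n-1)c^2<1$. For $n=2$ it forces parabolicity if and only if $2c^2\le1$.

## 1. Introduction

Fix $n\ge2$ and $k\ge1$. Write $X=(x,y)\in\mathbb R^n\times\mathbb R^k$ and $r=|x|$. An *end* is an integral $n$-varifold, with locally finite mass measure $\mu$, that is stationary outside a compact set. Properly immersed minimal submanifolds with compact boundary are examples. An end has *height at most $f$* if, outside a compact set, its support lies in $\{r\ge2,\ |y|\le f(r)\}$.

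A two-dimensional end is *parabolic* if, for every compact set, there are compactly supported Lipschitz functions equal to $1$ on that set with arbitrarily small Dirichlet integral. For a connected surface with nonempty boundary, this implies that bounded harmonic functions are determined by their boundary values, which is the definition in [N].

### Previous results

Collin, Kusner, Meeks and Rosenberg [CKMR] proved parabolicity and quadratic area growth for minimal surfaces in $\mathbb R^3$ of height $O(\log r)$. Neel [N] proved parabolicity for height $cr/\sqrt{\log r\,\log\log r}$, and quadratic area growth for height $cr/(\sqrt{\log r}\,\log\log r)$.

Colding and Minicozzi [CM1, CM2] proved the following for stationary integral varifolds.

* Height $r^\alpha$ with $\alpha<1$ forces Euclidean volume growth, in every dimension and codimension.
* Height $\varepsilon r$ with $\varepsilon$ small forces $\mu(B_R)\le CR^{n+c_n\varepsilon^2}$.
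* There are singular examples in $\mathbb R^3$ of height $\varepsilon r$ with growth at least $R^{2+4\varepsilon^2/5}$.
* The critical aperture for polynomial growth is at most $\max_s s/\cosh s\approx0.66$, as sums of dilated catenoids show.

Meeks' Quadratic Area Growth Conjecture ([M, Conjecture 13], restated in [MW]) asserts that a properly immersed minimal surface in $\mathbb R^3$ has quadratic area growth if and only if some double cone meets it in a compact set. The case of narrow cones is the motivating question of [CM2], where it is settled affirmatively for holomorphic curves in $\mathbb C^2$. Meeks also asked whether such regions carry a proper universal superharmonic function that is bounded below (see [N]).

### New results

Let $r=F(z)$ be the profile of the $n$-dimensional catenoid:
$$FF''=(n-1)(1+F'^2),\qquad F(0)=1,\quad F'(0)=0.$$
Let $s_*$ be the positive zero of $F-sF'$, and put $\varepsilon_n=s_*/F(s_*)$. For $0\le\varepsilon<\varepsilon_n$, write $\varepsilon=s/F(s)$ with $0\le s<s_*$, and set
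$$p(\varepsilon)=1+(n-1)\frac{1+\varepsilon^2}{1-\varepsilon F'(s)}.$$
This function increases from $n$ to $\infty$, and
$$p(\varepsilon)=n+n(n-1)\varepsilon^2+O(\varepsilon^4).\tag{1}$$
Put $p(\varepsilon)=\infty$ for $\varepsilon\ge\varepsilon_n$. When $n=2$, we have $F=\cosh$ and $\varepsilon_2=0.6627\ldots$

**Theorem 1.** Let $n=2$, $\varepsilon>0$ and $2<q<p(\varepsilon)$. There is a smooth, connected, complete, properly immersed minimal surface without boundary in $\{|x_3|\le\varepsilon r+1\}\subset\mathbb R^3$ that is not parabolic and whose area in $B_R$ is at least $c_0R^q$ for some $c_0>0$ and all large $R$.

So Meeks' conjecture is false, however narrow the cone. His question also has a negative answer for every region $\{r\ge r_0,\ |x_3|\le\varepsilon r\}$. Indeed, a surface is parabolic if it carries a function that tends to $+\infty$ and is superharmonic outside a compact set.

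The next theorem shows that the exponent $p(\varepsilon)$ in Theorem 1 is optimal.

**Theorem 2.** If $0<\varepsilon<\varepsilon_n$, every end of height at most $\varepsilon r+1$ satisfies $\mu(B_R)=O(R^{p(\varepsilon)})$. For all $n$ and $k$, the exponent cannot be lowered. In particular, the critical aperture for polynomial growth is exactly $\varepsilon_n$.

**Theorem 3.** Let $c>0$ and $\gamma=n(n-1)c^2$. Consider ends of height at most $cr/\sqrt{\log r}$.

(a) Every such end satisfies $\mu(B_R)=O(R^n(\log R)^\gamma)$.

(b) If $\gamma<1$, then $\mu(B_R)/(\omega_nR^n)$ converges to an integer. Here $\omega_n$ is the volume of the unit $n$-ball.

(c) If $n=2$ and $\gamma\le1$, every such end is parabolic.

(d) If $\gamma\ge1$, there is such an end, stationary in all of $\mathbb R^{n+k}$, with $\mu(B_R)\asymp R^n(\log R)^\gamma$. If $n=2$ and $\gamma>1$, it is not parabolic.

Thus, for proper minimal surfaces with compact boundary, both of Neel's conclusions hold for height $cr/\sqrt{\log r}$ with any $c<1/\sqrt2$. Remark 7 treats non-proper surfaces with arbitrary boundary.

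Two questions remain open. The examples in Theorem 3(d) are singular, so we do not show that $1/\sqrt2$ is optimal among smooth surfaces. Theorem 1 makes no claim about embedded surfaces.

Networks of catenoidal pieces meeting along circles were used in [CM2]. Desingularization by Scherk towers goes back to Traizet [T] and Kapouleas [Kap]; see also [CT]. The main new ingredients here are the sharp inequality of Lemma 4 and a construction that desingularizes infinitely many junctions at once, using two spare catenoidal ends at each junction.

## 2. A sharp monotonicity formula

The cone $\{|y|<\varepsilon_nr\}$ is foliated by the hypersurfaces
$$r=e^tF(s),\qquad |y|=e^ts,\qquad 0\le s<s_*,$$
with $t\in\mathbb R$. Since $F$ is even, $t$ is a smooth function on the cone. We have $e^t\le r\le Ce^t$. Let $N$ be the unit normal to the leaves in the direction of increasing $t$, and put
$$X_N=X\cdot N>0,\qquad Y=X_NN.$$
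Since $X\cdot\nabla t=1$, we have $\nabla t=N/X_N$. A superscript $S$ denotes projection to a plane $S$.

**Lemma 4.** For every $n$-plane $S$,
$$\operatorname{div}_SY\le p(|y|/r)\,|N^S|^2.$$
Equality holds if $k=1$ and $S$ contains the tangent space of the $SO(n)$-orbit through the point.

*Proof.* By continuity we may assume $z=|y|>0$. In the $(r,z)$-plane, $N$ is the unit vector along $(1,-F')$. Let $T$ be the unit vector along $(F',1)$, and put $X_T=X\cdot T$.

The catenoid equation gives $\nabla_TN=-\kappa T$, where $\kappa=(n-1)N_r/r$. Homogeneity gives $\nabla_XN=0$, so $\nabla_NN=\kappa(X_T/X_N)T$. Hence
$$\nabla_TY=-\kappa X_NT-\kappa X_TN,\qquad \nabla_NY=\kappa X_TT+\Big(1+\frac{\kappa X_T^2}{X_N}\Big)N.$$
The off-diagonal entries cancel in the symmetric part of $\nabla Y$.

Put $h=X_NN_r/r>0$, so that $\kappa X_N=(n-1)h$. Note that $1+\kappa|X|^2/X_N=p(z/r)$. The symmetric part of $\nabla Y$ therefore has these eigenvalues:

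* $-(n-1)h$ on $T$, and $p-(n-1)h$ on $N$;
* $Y_r/r=h$ on the $n-1$ angular directions in $x$;
* $Y_z/z=-hFF'/s$ on the $k-1$ angular directions in $y$.

The last is at most $-(n-1)h$, because $(FF')'\ge n-1$. Let $\Pi$ be the projection onto the angular directions in $x$. Then
$$\operatorname{sym}\nabla Y\le-(n-1)hI+nh\Pi+p\,N\otimes N,$$
with equality if $k=1$. Take the trace over $S$ and use $\operatorname{tr}_S\Pi\le n-1$. ∎

**Proposition 5.** Suppose an end has height at most $r\varepsilon(r)$, where $\varepsilon$ is continuous, nonincreasing and eventually less than $\varepsilon_n$. Fix $t_0$ large, and put
$$P(t)=p(\varepsilon(e^t)),\qquad E(t)=\exp\int_{t_0}^tP.$$
Then, for large $a$,
$$\mu(B_{e^a})\le CE(a),\qquad \int_{\{a\le t\le a+1\}}|\nabla^Sy|^2\,d\mu\le C\varepsilon(e^{a-1})^2E(a),\tag{2}$$
where $S$ is the approximate tangent plane.

*Proof.* Let $\mathfrak m$ be the push-forward of $|N^S|^2\mu$ under $t$. For $0\le g\in C_c^\infty(t_0,\infty)$, Lemma 4 gives, on the support of $\mu$,
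$$\operatorname{div}_S\Big(\frac{g(t)}{E(t)}Y\Big)\le\frac{g'(t)}{E(t)}|N^S|^2.$$
By stationarity, $\int g'E^{-1}\,d\mathfrak m\ge0$. So $E^{-1}\mathfrak m$ has a nonincreasing density, and $\mathfrak m([a-1,a+2])\le CE(a)$ for large $a$.

Next test stationarity with $\chi(t)^2(0,y)$, where $\chi$ is a cutoff equal to $1$ on $[a,a+1]$ and supported in $[a-1,a+2]$. Cauchy–Schwarz gives
$$\int\chi^2|\nabla^Sy|^2\,d\mu\le4\int\chi'(t)^2\frac{|y|^2}{X_N^2}|N^S|^2\,d\mu.$$
Since $X_N\asymp r$ on the support, the second estimate in (2) follows.

If $\nabla^Sy=0$, then $S$ is horizontal and $N^S\ne0$. By compactness, $|\nabla^Sy|^2+|N^S|^2$ has a positive lower bound. Thus $\mu\{a\le t\le a+1\}\le CE(a)$. Summing these bounds, and using $P\ge n$, gives the first estimate. ∎

Taking $\varepsilon(r)=\varepsilon+1/r$ proves the upper bound in Theorem 2. For $\varepsilon(r)=c/\sqrt{\log r}$, expansion (1) gives $E(t)\asymp e^{nt}t^\gamma$. This proves Theorem 3(a).

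For Theorem 3(c), use the cutoff that decreases linearly in $\log\log|X|$ from $1$ to $0$ over the interval $[L,2L]$. By (a), its Dirichlet integral is at most
$$CL^{-2}\sum_{1\le j\le e^{2L}+1}j^{\gamma-2}=O(1/L).$$

## 3. Integrality: proof of Theorem 3(b)

The next lemma is a variant of Allard's strong constancy lemma [A]. It needs no uniform mass bound. Let $\pi(x,y)=x$.

**Lemma 6.** Let $\Omega\subset\mathbb R^n$ be a bounded domain. Let $V_j$ be stationary integral $n$-varifolds in $\Omega\times\mathbb R^k$, each with bounded support, such that $\delta_j=\int|\nabla^Sy|^2d\mu_j\to0$. Then there are integers $q_j$ such that $\pi_\#\mu_j-q_j\,dx\to0$ as distributions on $\Omega$.

*Proof.* Let $H$ be the upper left $n\times n$ block of the orthogonal projection onto $S$. Its eigenvalues lie in $[0,1]$, and $\operatorname{tr}(I-H)=|\nabla^Sy|^2$. The Jacobian of $\pi|_S$ is $J=\sqrt{\det H}$. Hence
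$$|1-J|+|H-JI|\le C|\nabla^Sy|^2.$$

By the area formula, $\pi_\#(J\mu_j)=Q_j\,dx$ with $Q_j$ integer-valued. The measures $\pi_\#\mu_j-Q_j\,dx$ and $E_j=\pi_\#((H-JI)\mu_j)$ have total variation $O(\delta_j)$. Testing stationarity with fields $(\xi(x),0)$ gives
$$\nabla Q_j=-\operatorname{div}E_j\quad\text{in }\Omega.$$

Extend $E_j$ by zero and put $w_j=-\Delta^{-1}\operatorname{div}\operatorname{div}E_j$, using the Newtonian potential. Then $w_j\to0$ as distributions. Also $h_j=Q_j-w_j$ is harmonic in $\Omega$, so $w_j\in L^1_{\rm loc}(\Omega)$. The weak $(1,1)$ Calderón–Zygmund estimate, applied to mollifications of $E_j$, gives
$$|\{x\in\Omega:|w_j|>\lambda\}|\le C\delta_j/\lambda.$$
Thus $w_j\to0$ in measure as well.

The harmonic functions $\nabla h_j$ tend to zero as distributions, hence locally uniformly. So there are constants $c_j$ with $Q_j-c_j\to0$, both as distributions and locally in measure. Since $Q_j$ is integer-valued, $\operatorname{dist}(c_j,\mathbb Z)\to0$. ∎

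Now let $\gamma<1$, and let $\mu_R$ be the mass measure of the end dilated by $1/R$. By (2), over any fixed annulus $\Omega\Subset\mathbb R^n\setminus\{0\}$,
$$\int_{\Omega\times\mathbb R^k}|\nabla^Sy|^2\,d\mu_R\le C(\log R)^{\gamma-1}\to0.$$

Fix $\varphi\in C_c^\infty(\mathbb R^n\setminus\{0\})$ with integral $1$. By Lemma 6, the distance from $\int\varphi(x)\,d\mu_R$ to $\mathbb Z$ tends to zero. This integral is continuous in $R$, so it converges to a single integer $Q$. Applying Lemma 6 again gives $\pi_\#\mu_R\to Q\,dx$ on $\mathbb R^n\setminus\{0\}$. Sum over dyadic annuli and use $|X|/r\to1$ to obtain $\mu(B_R)/(\omega_nR^n)\to Q$. ∎

**Remark 7.** Neel's parabolicity theorem allows stochastically complete surfaces with arbitrary boundary. In that generality, parabolicity in his sense holds in $\{r\ge r_0,\ |x_3|\le cr/\sqrt{\log r}\}$, provided $12c^2<1$ and $r_0$ is large.

To see this, put $w=x_3/r$ and $g=\log r-w^2$. The inequality $r^2|\Delta\log r|\le|\nabla x_3|^2$ of [CKMR] gives
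$$r^2\Delta g\le-(1-2w^2)|\nabla x_3|^2+8|w||\nabla x_3||\nabla r|-4w^2|\nabla r|^2.$$
Also $|\nabla r|\le r|\nabla g|+2|w||\nabla x_3|$. By Young's inequality,
$$\Delta g\le(12+o(1))w^2|\nabla g|^2\le|\nabla g|^2/g$$
for large $r$. Thus $\log g$ is positive and superharmonic, so Brownian paths are almost surely bounded in $\mathbb R^3$. Since $\Delta|X|^2=4$, they have finite lifetime. By stochastic completeness, they hit the boundary.

## 4. Networks of catenoids

Give the half-plane $\{(r,z):r>0\}$ the metric $r^{2n-2}(dr^2+dz^2)$. Rotating a geodesic about the $z$-axis produces a minimal hypersurface in $\mathbb R^{n+1}$. Unit vectors below are Euclidean.

If $\phi$ is the angle of a geodesic with the $r$-axis, then $r^{n-1}\sin\phi$ is constant. So where the geodesic is a graph over $r$,
$$r\,\frac{d\phi}{dr}=-(n-1)\tan\phi.\tag{3}$$
In particular, increasing geodesic graphs are strictly concave. Both ends of a non-horizontal geodesic go to $r=\infty$ with height $O(\log r)$.

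A locally finite network of geodesic arcs with positive integer multiplicities is *balanced* if the outgoing unit tangents at each vertex, counted with multiplicity, sum to zero. Its rotation is then a stationary integral varifold in $\mathbb R^{n+1}\subset\mathbb R^{n+k}$.

Consider a geodesic in $\{|z|<\varepsilon_nr\}$ with unit tangent $e$ satisfying $N\cdot e>0$. On its rotation, minimality gives $\operatorname{div}_SY=r^{1-n}\partial_e(r^{n-1}Y\cdot e)$. Also $\partial_et=(N\cdot e)/X_N$. The equality case of Lemma 4 therefore gives
$$\frac d{dt}\log\big(r^{n-1}Y\cdot e\big)=p(|z|/r).\tag{4}$$

For $v=(r,z)$ with $0<z<\varepsilon_nr$, write $\bar v=(r,-z)$. The *rung* at $v$ is the arc of the leaf of the foliation from $\bar v$ to $v$. Its final unit tangent is $T$.

### 4.1. Proof of Theorem 3(d)

Put $\varepsilon=c/\sqrt{\log r}$, $f=r\varepsilon$ and $\phi_*=\arctan f'$. Then $\phi_*=\varepsilon+O(\varepsilon^3)$ and $r\phi_*'=O(\varepsilon^3)$. Implicit constants depend only on $n$ and $c$, and $r_0$ will be large.

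We build a network symmetric under $z\mapsto-z$, with upper vertices $v_j=(r_j,z_j)$. Two geodesics leave $v_j$ in the direction of increasing $r$:

* a *rail*, of multiplicity $A_j$ and initial angle $\phi_j$;
* a *diagonal*, of multiplicity $4$ and initial angle $-\psi_j$, where $\psi_j\in[\pi/6,\pi/3]$.

We maintain the conditions
$$\tfrac12f(r_j)\le z_j\le f(r_j),\qquad A_j\varepsilon(r_j)^2\ge100,\qquad 0\le\phi_*(r_j)-\phi_j\le20/A_j.\tag{5}$$
Start with $z_0=f(r_0)$, $\phi_0=\phi_*(r_0)$, $\psi_0=\pi/4$ and $A_0=\lceil200\,\varepsilon(r_0)^{-2}\rceil$.

**The next vertex.** Let $v_{j+1}$ be the first point where the rail from $v_j$ meets the reflected diagonal from $\bar v_j$. By (3) and (5),
$$\log(r_{j+1}/r_j)=(1+O(\varepsilon))\,\frac{2z_j}{r_j}\cot\psi_j\in[\varepsilon/2,4\varepsilon].$$
Along this rail, (3) shows that $\phi_*-\phi$ is increasing, is $O(\varepsilon^2)$, and is at least $\varepsilon^2/4$ on arrival. Let $\phi_-$ and $\psi_-$ be the arrival angles of the rail and the diagonal.

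**Balancing.** Identify the plane with $\mathbb C$ and evaluate $\phi_*$ and $T$ at $v_{j+1}$. We have
$$\operatorname{Im}\big(A_je^{i(\phi_--\phi_*)}\big)\le-20,\qquad \operatorname{Im}(e^{-i\phi_*}T)\in(\tfrac12,1].$$
So there is a positive integer $D=O(A_j\varepsilon^2)$ with
$$\operatorname{Im}\big(e^{-i\phi_*}(A_je^{i\phi_-}+DT)\big)\in[-9,-8].$$
Insert the rung at $v_{j+1}$ with multiplicity $D$, and put
$$W(\psi)=A_je^{i\phi_-}+DT+4e^{i\psi_-}-4e^{-i\psi}.$$
Then $W=A_j(1+O(\varepsilon))$ and $d|W|/d\psi=4\sin\psi+O(\varepsilon)$. Thus $|W|$ increases by more than $1$ over $[\pi/6,\pi/3]$. Choose $\psi_{j+1}$ in this interval so that $|W|$ is an integer, and define
$$A_{j+1}e^{i\phi_{j+1}}=W(\psi_{j+1}).$$
The vertex is now balanced. Since $\operatorname{Im}(e^{-i\phi_*}W)\in[-17,0]$, the third condition of (5) holds at $j+1$.

**The height.** The upper rails built so far form a graph $z(r)$ with $0\le f'-z'\le C\varepsilon^2$. Integrating from $r_0$ gives
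$$0\le f-z\le C\varepsilon^2r.\tag{6}$$
This proves the first condition of (5).

**The multiplicity.** Let $I(t)$ be the sum, with multiplicity, of $r^{n-1}Y\cdot e$ over the two rails and two diagonals crossing the leaf $t$. All four terms are positive. The function $I$ is continuous at the vertices, because they are balanced and $Y\cdot T=0$.

The diagonals contribute a fraction $O(\varepsilon^2)$ of $I$, and $p=n+O(\varepsilon^2)$ on them. On the rails, (1) and (6) give $p=n+n(n-1)\varepsilon^2+O(\varepsilon^3)$. So (4) yields
$$(\log I)'=n+\gamma/t+O(t^{-3/2}).$$
At each vertex $v_l$ with $l\le j+1$, we have $I=2A_le^{nt}(1+O(\varepsilon))$. Therefore
$$A_{j+1}=\big(1+O((\log r_0)^{-1/2})\big)\,A_0\Big(\frac{\log r_{j+1}}{\log r_0}\Big)^{\gamma},\tag{7}$$
uniformly in $j$. Since $\gamma\ge1$, the second condition of (5) follows. This closes the induction.

**Conclusion.** We have $r_j\to\infty$, because $\log(r_{j+1}/r_j)\ge\varepsilon(r_j)/2$. The rails, diagonals and rungs lie in $\{|z|\le f(r)\}$. Prolong the four initial geodesics backwards to infinity. This balances $v_0$ and $\bar v_0$ and adds only ends of height $O(\log r)$. By (7) and Theorem 3(a), $\mu(B_R)\asymp R^n(\log R)^\gamma$.

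Finally let $n=2$ and $\gamma>1$. Then $\int dr/(Ar)<\infty$ along the upper rails, where $A$ is the multiplicity. Cauchy–Schwarz along each meridian gives a positive lower bound for the Dirichlet integral of any compactly supported function equal to $1$ on the first vertex circle. So the end is not parabolic. ∎

### 4.2. A ladder with finitely many vertex types

Let $n<q<p(\varepsilon)$. Choose $0<\varepsilon'<\varepsilon''<\min(\varepsilon,\varepsilon_n)$ with $p(\varepsilon')>q$, and put $v=(1,\varepsilon')$.

Fix $\lambda>1$ close to $1$. The *rail* is now the short geodesic from $v$ to $\lambda v$. It is an increasing concave graph in $\{\varepsilon'\le z/r\le\varepsilon''\}$. Let $e_+$ and $e_-$ be its initial and final unit tangents. Since $X_N>0$, for $\lambda$ close to $1$ the slopes satisfy
$$0<\operatorname{slope}(e_-)<\varepsilon'<\operatorname{slope}(e_+)<\operatorname{slope}(T).$$
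Hence $\beta e_+=e_-+\beta'T$ with $\beta,\beta'>0$. Taking the inner product with $Y(v)$ gives $\beta=(Y(v)\cdot e_-)/(Y(v)\cdot e_+)$. By (4) and homogeneity,
$$\lambda^n\beta=\exp\int_{\rm rail}p\,dt\ge\lambda^{p(\varepsilon')}>\lambda^q.$$

Consider the sums $e_1+e_2$ of two distinct unit vectors with angles strictly between $0$ and that of $e_-$. They form a nonempty open set $U$. Choose a positive integer $K$ so that the dilate $KU$ meets every translate of the lattice $2\mathbb Ze_++2\mathbb ZT$. For each even $A$ there are then even integers $B,D$ and such vectors $e_1,e_2$ with
$$-Ae_-+Be_+-DT+K(e_1+e_2)=0.\tag{8}$$
As $A\to\infty$, we have $B/A\to\beta$ and $D/A\to\beta'$. Fix $A$ so large that
$$D>0,\qquad (B-1)/A>\lambda^{q-n}>1.\tag{9}$$

We now define an abstract graph $G$, with multiple edges and rays, together with a map to the half-plane. Distinct vertices and edges may have the same image. Put $N_0=A$ and $N_{j+1}=\lfloor BN_j/A\rfloor$.

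1. Place $N_j$ *upper vertices* at $\lambda^jv$. Each has $A$ incoming rail slots and $B$ outgoing rail slots.
2. Join every incoming slot at level $j+1$ to its own outgoing slot at level $j$ by a dilate of the rail. Fewer than $A\le N_j$ outgoing slots are left over. Arrange that they belong to distinct vertices, and prolong their rails to geodesic rays.
3. Fill the incoming slots at level $0$ with geodesic rays leaving in the direction $-e_-$.
4. At each vertex attach $K$ geodesic rays in each of the directions $e_1$ and $e_2$.
5. Add the mirror image under $z\mapsto-z$, and join each upper vertex to its mirror image by $D$ rungs.

Every vertex is balanced by (8) and has even valence. By concavity, the rays in steps 2 and 4 stay in $\{0<z\le\varepsilon''r\}$. So the network lies in $\{|z|\le\varepsilon''r\}$, apart from compact parts of finitely many rays.

Replace $G$ by one of its connected components. Each upper vertex has at least $B-1$ outgoing and at most $A$ incoming compact rails. So, by (9), for large $j$,
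$$\#\{\text{upper vertices at level }j\}\ge c_0\lambda^{(q-n)j}.\tag{10}$$
The rotated network therefore has $\mu(B_R)\ge c_1R^q$ for large $R$. This completes the proof of Theorem 2. ∎

## 5. Desingularization

From now on $n=2$. The *star* of a vertex is that vertex together with its incident edges and rays. The graph $G$ of §4.2 has the following properties.

* **(G1)** Up to dilation there are finitely many stars. Each region $\{r\le R\}$ contains finitely many vertices. All edges and rays are arcs of catenaries.
* **(G2)** At each vertex the outgoing unit tangents are even in number, sum to zero, and include three pairwise non-parallel vectors.
* **(G3)** At each vertex there are two rays with non-parallel initial tangents. We fix two such rays and call them *free*.
* **(G4)** The rotation of each compact edge carries a positive rotationally invariant Jacobi field.

For (G4), use vertical translation on the rails and $X_N$ on the rungs.

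**Proposition 8.** Suppose $G$ satisfies (G1)–(G4). For every large integer $m$ there is a properly immersed minimal surface $M\subset\mathbb R^3$ without boundary with the following properties.

1. $M$ consists of a compact connected *core* for each vertex and an annulus for each edge or ray, joined according to $G$.
2. Each piece lies within distance $Cr/m$ of the rotation of the corresponding vertex, edge or ray, with $C$ independent of $m$.
3. For fixed $m$, the union of two adjacent cores and an annulus joining them is, after rescaling, uniformly bi-Lipschitz to one of finitely many compact connected surfaces.

Below, constants are independent of $m$. By (G1) they are also independent of the vertex or edge. We fix $\alpha\in(0,1)$ and write $|\cdot|_{l,\alpha}$ for the $C^{l,\alpha}$ norm on a unit ball about a point.

### 5.1. Saddle towers

We use Karcher's saddle towers ([Kar], [PT]; see the summary in [CT, §2]). There is one for each convex polygon with an even number of unit sides, provided it is neither a segment nor a parallelogram. Collinear sides are allowed.

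By (G2), the outgoing tangents $e_i$ at a vertex are the sides of such a polygon. The corresponding tower is a minimal surface $\Sigma\subset\mathbb R^2\times(\mathbb R/2\pi\mathbb Z)$, with coordinates $(\xi,\vartheta)$, and it has these properties.

* It is conformally a sphere with one puncture for each $e_i$. Its Gauss map $\nu$ extends over the punctures, with horizontal limits $n_i\perp e_i$.
* Its $i$-th end, or *wing*, is a graph $\xi=\sigma e_i+g_i(\sigma,\vartheta)n_i$ over $\sigma\ge\sigma_0$. Here $g_i$ is a constant plus a function that is $O(e^{-\sigma})$ with all derivatives.
* It is invariant under $\vartheta\mapsto-\vartheta$. This reflection fixes a circle through the punctures, and $\nu_3$ vanishes exactly on that circle, since each half of $\Sigma$ is conjugate to a Jenkins–Serrin graph.

We call a function *even* if it is invariant under this reflection.

Fix a reflection-equivariant vector field $\tilde\nu$ along $\Sigma$ with $\tilde\nu\cdot\nu>0$ and $\tilde\nu=n_i$ on the $i$-th wing. The linearized mean curvature for the displacement $u\tilde\nu$ is
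$$L_\Sigma u=(\Delta_\Sigma+|\nabla\nu|^2)\big((\tilde\nu\cdot\nu)u\big).$$
Let $\eta(\sigma)$ be a cutoff on the wings that vanishes for $\sigma\le\sigma_0+1$ and equals $1$ for $\sigma\ge\sigma_0+2$. Off the wings, put $\sigma=\sigma_0$ and $\eta=0$.

**Lemma 9.** If $f$ is even and $|f|_{0,\alpha}\le e^{-\sigma}$, then $L_\Sigma u=f$ has an even solution, depending linearly on $f$, of the form
$$u=u'+\eta\,(c_i+\beta_i\sigma)\quad\text{on wing }i.$$
Here $|u'|_{2,\alpha}\le Ce^{-\sigma/2}$ on $\Sigma$, $|c_i|+|\beta_i|\le C$, and $\beta_i=0$ except on the two free wings.

*Proof.* We first show that the even kernel of $\Delta+|\nabla\nu|^2$ on the sphere is spanned by $\nu_1,\nu_2$. This is a result of Cosín and Ros [CR], and we include a proof by conjugate Jacobi fields.

Let $u$ be in this kernel, and work on the closed half-sphere $\mathbb D$. Choose conformal coordinates with $\nu\times\partial_1\nu=\partial_2\nu$. Since $u$ and $\nu$ solve the same equation, there is $Z:\mathbb D\to\mathbb R^3$ with
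$$\partial_1Z=\nu\,\partial_2u-u\,\partial_2\nu,\qquad \partial_2Z=u\,\partial_1\nu-\nu\,\partial_1u.$$
The functions $u,\nu_1,\nu_2$ satisfy the Neumann condition, so we may take $Z_1=Z_2=0$ on $\partial\mathbb D$.

We have $\Delta Z\cdot\nu=0$ and $\sum_l\partial_lZ\cdot\partial_l\nu=0$. Hence $Z\cdot\nu$ is a Jacobi field vanishing on $\partial\mathbb D$. So is $\nu_3$, which does not change sign. By simplicity of the first Dirichlet eigenvalue, $Z\cdot\nu$ is a multiple of $\nu_3$. After adding a constant to $Z_3$, we have $Z\cdot\nu=0$.

Differentiating this identity gives $Z\cdot\partial_1\nu=-\partial_2u$ and $Z\cdot\partial_2\nu=\partial_1u$. It follows that $W=u\nu-\nu\times Z$ has zero derivative. Thus $u=W\cdot\nu$ with $W$ constant, and evenness forces $W_3=0$.

Now we solve the equation. For a horizontal vector $W$, Green's formula on wing $i$ gives
$$\int(W\cdot\nu)\,L_\Sigma(\eta\sigma)=2\pi\,W\cdot n_i.$$
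The normals $n_i$ of the two free wings are independent. So there are unique coefficients $\beta_i$ on these wings for which $\tilde f=f-L_\Sigma(\eta\beta_i\sigma)$ is orthogonal to $\nu_1$ and $\nu_2$. We still have $\tilde f=O(e^{-\sigma})$.

Transfer the equation with right side $\tilde f$ conformally to the sphere. A conformal coordinate $\zeta$ at a puncture satisfies $|\zeta|\asymp e^{-\sigma}$. So the right side becomes $O(|\zeta|^{-1})$, which is in $L^{4/3}$. The Fredholm alternative gives an even solution bounded in $W^{2,4/3}\subset C^{0,1/2}$. On wing $i$ it equals $c_i+O(e^{-\sigma/2})$. Since $\tilde\nu\cdot\nu=1+O(e^{-2\sigma})$, Schauder estimates on the wings finish the proof. ∎

### 5.2. The approximate surface

Put $\tau=1/m$. We work modulo rotation by $2\pi\tau$, and write the polar angle as $\tau\vartheta$ with $\vartheta\in\mathbb R/2\pi\mathbb Z$. In §§5.2–5.3 the word "edge" includes rays.

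**Graphs over edges.** Parametrize an edge from a vertex by $\Gamma(\ell)$, with $|\Gamma'|=\rho$, where $\rho(\ell)=r(\Gamma(\ell))$. Then $\rho$ is a multiple of $\cosh(\ell-\ell_e)$ for some constant $\ell_e$. Let $\mathbf n(\ell)$ be a unit normal to the edge.

The *graph* of a function $w(\sigma,\vartheta)$ is the surface with polar angle $\tau\vartheta$ and $(r,z)$-coordinates
$$\Gamma(\tau\sigma)+\tau\rho(\tau\sigma)\,w\,\mathbf n(\tau\sigma).$$
Its mean curvature, multiplied by $\tau\rho$, has the form
$$a^{ij}(\tau\sigma,\tau w,\partial w)\,\partial_{ij}w+\tau\,b(\tau\sigma,\tau w,\partial w).\tag{11}$$

To see this, use ambient coordinates $(\ell,h,\theta)$, where $(r,z)=\Gamma+h\rho\mathbf n$ and $\theta$ is the polar angle. The Euclidean metric is $\rho^2$ times a metric whose coefficients have bounded derivatives and equal the identity matrix at $h=0$. The derivatives of $\log\rho$ are also bounded. Consequently:

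* $a^{ij}$ and $b$ do not depend on $\tau$, and all their derivatives are uniformly bounded when $\tau w$ is small and $\partial w$ is bounded;
* $a^{ij}(\ell,0,\cdot)$ are the coefficients of the mean curvature operator for graphs over a flat plane;
* $b(\ell,0,0)=0$, because the catenoid is minimal.

The linearization of (11) at $w=0$ is
$$L_eu=\rho^{-1}\big(\partial_\sigma^2+\partial_\vartheta^2+\tau^2V\big)(\rho u),\qquad V=2\operatorname{sech}^2(\ell-\ell_e),\quad \ell=\tau\sigma.$$

**Assembly.** Fix $\ell_0>0$ so that every edge has $\ell$-length greater than $6\ell_0$. Let $\chi$ be a fixed smooth cutoff function of $\tau\sigma$, equal to $1$ for $\tau\sigma\le\ell_0$ and to $0$ for $\tau\sigma\ge2\ell_0$.

At a vertex $v$, place the part of its tower off the wings by the map
$$(\xi,\vartheta)\mapsto\big(v+\tau r(v)\xi,\ \tau\vartheta\big).$$
On the $i$-th edge at $v$, take $\mathbf n(0)=n_i$ and use the graph of $w_0=\chi g_i$ for $\sigma\ge\sigma_0+1$. On a compact edge do this from both ends. The middle of the edge is then an exact catenoid.

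Perturb this surface by an even function $u$. On the towers use the displacement $u\tilde\nu$, and on the edges replace $w_0$ by $w_0+u$. For $\sigma_0\le\sigma\le\sigma_0+1$, the two prescriptions differ by $O(\tau)$ in the coordinates $(\xi,\vartheta)$, smoothly in $u$. Interpolate between them with a fixed cutoff. Interpolate the normalizing factors $\tau r(v)$ and $\tau\rho$ in the same way. The *core* is the part of the tower with $\sigma\le\sigma_0+1$.

Let $\mathcal M(u)$ be the normalized mean curvature of the perturbed surface. Globally, $u$ and $\mathcal M(u)$ are sections of the normal line bundle, so no orientability assumption is needed.

**Norms.** On an edge, let $d$ be the coordinate $\sigma$ measured from the nearer vertex. Off the wings, let $d=\sigma_0$. Put $\omega=e^{-d/2}+\tau$. Define Banach spaces $\mathcal X$ and $\mathcal Y$ of even sections by
$$\|u\|_{\mathcal X}=\sup\Big[\Big(\frac1{1+d}+\tau\Big)|u|+|\partial u|+\frac{|\partial^2u|_{0,\alpha}}{\omega}\Big],\qquad \|f\|_{\mathcal Y}=\sup\frac{|f|_{0,\alpha}}\omega.$$

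We have $w_0=O(1)$, $\partial w_0=O(e^{-d}+\tau)$ and $\partial^2w_0=O(e^{-d}+\tau^2)$. Each $g_i$ solves the flat minimal surface equation, so (11) gives $\mathcal M(0)=O(\tau\omega)$ on the edges. On the cores, $\mathcal M(0)=O(\tau)$.

If $\|u\|_{\mathcal X}\le\delta$ for a small fixed $\delta$, then $\tau u$ and $\partial u$ are small, while $\partial^2(w_0+u)$ and $\tau$ are $O(\omega)$. Hence (11) gives
$$\|\mathcal M(0)\|_{\mathcal Y}\le C\tau,\qquad \|D^2\mathcal M(u)\|_{\mathcal X\times\mathcal X\to\mathcal Y}\le C\quad\text{for }\|u\|_{\mathcal X}\le\delta.\tag{12}$$

Let $\mathcal L=D\mathcal M(0)$. Differentiating (11) and using the bounds on $w_0$ gives two comparisons. On the edges,
$$|(\mathcal L-L_e)u|_{0,\alpha}\le C(e^{-d}+\tau^2)\|u\|_{\mathcal X}.\tag{13}$$
Here we used $\tau\omega\le2(e^{-d}+\tau^2)$. On a core and the adjacent region $\tau d\le\ell_0$,
$$|(\mathcal L-L_\Sigma)u|_{0,\alpha}\le C\tau\big(|\partial u|_{1,\alpha}+\omega|u|_{0,\alpha}\big).\tag{14}$$

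### 5.3. The linear problem

**Lemma 10.** For large $m$, the operator $\mathcal L:\mathcal X\to\mathcal Y$ has a right inverse $\mathcal R$ bounded independently of $m$.

*Proof.* Let $\|f\|_{\mathcal Y}\le1$. We construct $u$, linearly in $f$, with $\|u\|_{\mathcal X}\le C$ and $\|\mathcal Lu-f\|_{\mathcal Y}=o(1)$ as $\tau\to0$, uniformly in $f$. A Neumann series then gives $\mathcal R$.

*Step 1: the edges.* On each edge write $\eta(d)f=\bar f+f^\perp$, where $\bar f$ is the mean in $\vartheta$.

On functions with zero mean in $\vartheta$, the Green kernel of the flat infinite cylinder decays like $e^{-|\sigma-\sigma'|}$. Since $\log\omega$ is $\frac12$-Lipschitz, we obtain $u^\perp$ with
$$(\partial_\sigma^2+\partial_\vartheta^2)u^\perp=f^\perp,\qquad |u^\perp|_{2,\alpha}\le C\omega.$$
Thus $L_eu^\perp=f^\perp+O(\tau\omega)$.

For the mean, put $\bar u=\tau^{-1}h(\tau\sigma)$, where
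$$\rho^{-1}(\partial_\ell^2+V)(\rho h)=\tau^{-1}\bar f.\tag{15}$$
Then $L_e\bar u=\bar f$. The right side of (15) has $L^1$ norm at most $C$ on every $\ell$-interval of length $1$. We solve (15) as follows.

* On a compact edge, impose $h=0$ at both ends. This problem is uniquely solvable by (G4).
* On a ray, impose $h(0)=h'(0)=0$. The homogeneous solutions for $\rho h$ are $\tanh s$ and $1-s\tanh s$, with $s=\ell-\ell_e$. Since $\rho\asymp\rho(0)e^\ell$, the solution kernel for $h$ and its $\ell$-derivative are bounded by $C(1+\ell-\ell')e^{-(\ell-\ell')}$.

In both cases $|h|+|h'|\le C$, and $h$ vanishes at the vertices. Hence $|\bar u|\le C\min(d,\tau^{-1})$ and $|\partial\bar u|\le C$. The equation then gives $|\partial^2\bar u|_{0,\alpha}\le C\omega$.

Put $u_1=\eta(d)(\bar u+u^\perp)$. Then $\|u_1\|_{\mathcal X}\le C$, and (13) gives
$$|f-\mathcal Lu_1|_{0,\alpha}\le C(e^{-d}+\tau^2).$$

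*Step 2: the towers.* Cut off $f-\mathcal Lu_1$ between $d=\log m$ and $d=\log m+1$. The discarded outer part has $\mathcal Y$-norm $O(\tau^{1/2})$. What remains is a sum of disjointly supported functions $f_v$, one on each tower, with $|f_v|_{0,\alpha}\le Ce^{-\sigma}$. Lemma 9 gives
$$f_v=L_\Sigma(u'+\eta c_i)+L_\Sigma(\eta\beta_i\sigma).$$

On a free ray let $J=\tau^{-1}h(\tau\sigma)$, where $h$ solves the homogeneous equation (15) with $h(0)=0$ and $h'(0)=1$. Then $L_eJ=0$ and $\|\eta J\|_{\mathcal X}\le C$. Also $J\to\sigma$ smoothly on bounded sets as $\tau\to0$.

Define $u_2$ near each vertex and along its edges by
$$u_2=\chi\,(u'+\eta c_i)+\eta\beta_iJ.$$
The last term occurs only on free rays, so it needs no cutoff at infinity. The contributions of different vertices have disjoint supports, and $\|u_2\|_{\mathcal X}\le C$.

We estimate the two terms of $u_2$ separately. First,
$$\mathcal L\big(\chi(u'+\eta c_i)\big)-\chi L_\Sigma(u'+\eta c_i)=O(\tau\omega).$$
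Where $\tau d\le\ell_0$, this follows from (14). Elsewhere both terms are $O(\tau^2)$.

Second, consider $\mathcal L(\eta J)-\chi L_\Sigma(\eta\sigma)$, and fix a large number $\Lambda$. For $d\le\Lambda$ this difference tends to zero with $\tau$, by (14). For $d\ge\Lambda$, by (13), both terms are at most
$$C(e^{-d}+\tau^2)\le C(e^{-\Lambda/2}+\tau)\,\omega.$$
Since $\Lambda$ is arbitrary, the difference is $o(1)$ in $\mathcal Y$.

Finally, $\chi f_v=f_v$ for large $m$. So $u=u_1+u_2$ has the required properties. ∎

*Proof of Proposition 8.* By (12) and Lemma 10, the map $f\mapsto f-\mathcal M(\mathcal Rf)$ is a contraction of a ball of radius $C\tau$ in $\mathcal Y$ when $m$ is large. Its fixed point gives $u$ with $\mathcal M(u)=0$ and $\|u\|_{\mathcal X}\le C\tau$.

In particular, $|u|\le C$ and $|\partial u|\le C\tau$ everywhere, and $u=O(\tau)$ on the cores. So the perturbed surface is immersed, and it is smooth by elliptic regularity.

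Let $M$ be its pull-back under the $m$-fold covering of the quotient by $\mathbb R^3\setminus\{r=0\}$. Each core and each annulus contains a loop going once around the $\vartheta$-circle, so its pull-back is connected. This gives property 1. The bounds on $u$ and (G1) give properties 2 and 3.

By (G1), only finitely many pieces meet a given ball, and each piece is proper. Hence $M$ is properly immersed. ∎

## 6. Proof of Theorem 1

Apply Proposition 8 to the connected graph $G$ of §4.2. The surface $M$ is connected and properly immersed, hence complete. Since $\varepsilon''<\varepsilon$, for large $m$ it lies in $\{|x_3|\le\varepsilon r\}$ outside a compact set. After a dilation it lies in $\{|x_3|\le\varepsilon r+1\}$.

A core at level $j$ lies in $B_{C\lambda^j}$ and has area at least a fixed multiple of $\lambda^{2j}$. So (10) gives the lower bound on area.

It remains to show that $M$ is not parabolic. Let $\varphi$ be a compactly supported Lipschitz function on $M$. For each upper vertex $v$, let $g(v)$ be the mean of $\varphi$ over its core. Write $v\to v'$ for the compact upper rails, directed outward and counted with multiplicity.

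Each upper vertex has at least $B-1$ outgoing and at most $A$ incoming compact rails, and $B-1-A\ge1$ by (9). Therefore
$$\sum_vg(v)^2\le\sum_{v\to v'}\big(g(v)^2-g(v')^2\big)\le C\Big(\sum_vg(v)^2\Big)^{1/2}\Big(\sum_{v\to v'}\big(g(v)-g(v')\big)^2\Big)^{1/2}.$$

The Dirichlet integral is scale invariant. By property 3 and the Poincaré inequality, $(g(v)-g(v'))^2$ is at most a constant times the Dirichlet integral of $\varphi$ over the two cores and the annulus joining them. These sets have bounded overlap, so
$$\sum_vg(v)^2\le C\int_M|\nabla\varphi|^2.$$
If $\varphi=1$ on a fixed upper core, its Dirichlet integral is thus at least $1/C$. Hence $M$ is not parabolic. ∎
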